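\documentclass{amsart}
\usepackage{amssymb,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\chb}{\underline{\chi}}
\newcommand{\hch}{\widehat{\chi}}
\newcommand{\hchb}{\underline{\widehat{\chi}}}
\newcommand{\gb}{\overline{g}}
\newcommand{\Db}{\overline{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} (\emph{#2})}
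\newcommand{\Part}[2]{\smallskip\noindent\textbf{Part #1:} (\emph{#2})}

\begin{document}

\title{Dispersion of Large Non-Trapping, Radiating Vacuum Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider solutions of the Einstein vacuum equations in $1+3$ dimensions which have bounded geometry and are asymptotically flat at null infinity, uniformly in retarded time. No smallness and no decay in time are assumed. We prove that a non-trapping solution radiates away all of its Bondi mass and converges to flat space. In axisymmetry, non-trapping has its usual meaning: light rays escape in bounded time. Without symmetry we use the stronger condition that the cylinders $r=const$ are convex for light rays. In both cases it follows that eternal solutions, in particular time-periodic ones, are flat, and that the time needed to disperse depends only on the a priori bounds.
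\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $g$ be a smooth, asymptotically flat Lorentzian metric on a region of $\R\times\R^3$ which solves
\begin{equation}\label{eve}
\Ric(g)=0 .
\end{equation}
A solution which stays regular and forms no black hole is expected to lose its energy to gravitational radiation and to become flat. The stability of Minkowski space \cite{CK} confirms this for small data. For large data one has to exclude \emph{geons} \cite{BH}, that is, packets of gravitational waves held together by their own field.

Oliver \cite{Ol} proved decay for linear waves on large, non-trapping, radiating spacetimes, which he introduced as a model for a system emitting gravitational waves. His theorem assumes that the metric varies ever more slowly at late times and that local energy decay holds. Here we ask whether the spacetime itself must decay, when it solves \eqref{eve} and is only known to be bounded and non-trapping. We show that it must.

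\subsection{Assumptions on the metric}

Write $r=|x|$ and $u=t-r$. For an interval $I$ let $\cM_I=\{u\in I\}\subset\R\times\R^3$. We refer to $(u,x^i)$ as \emph{Bondi coordinates} and write $\widetilde\partial_x$ for derivatives at constant $u$.

\begin{assum}[Bounded geometry]\label{A1}
In $(t,x^i)$ coordinates $g^{tt}\leqslant -c_0$, $g_{ij}\geqslant c_0\delta_{ij}$, and $|\partial^J g_{\alpha\beta}|\leqslant C_J$ for every multi-index $J$.
\end{assum}

\begin{assum}[Uniform asymptotic flatness]\label{A2}
There are $R_0\geqslant1$ and $\frac12<\delta<1$ such that, in Bondi coordinates and for $r\geqslant R_0$,
\begin{equation}\label{bondi}
g^{uu}=0,\qquad g^{ui}=-\frac{x^i}{r},\qquad
|\partial_u^k\widetilde\partial_x^J(g^{ij}-\delta^{ij})|\leqslant C_{k,J}\,r^{-\delta-|J|}\quad\text{for all }k,J .
\end{equation}
\end{assum}

We fix the constants in these assumptions once and for all. They may be of any size. A solution of \eqref{eve} on $\cM_I$ which satisfies both assumptions is called \emph{admissible}, and it is called \emph{eternal} if in addition $I=\R$.

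\begin{rem}
The two identities in \eqref{bondi} fix the Newman--Unti gauge: $u$ is an optical function and $r$ is an affine parameter. In contrast with \cite{Ol}, a $u$-derivative gains nothing. As far as the assumptions can tell, the metric might oscillate and emit waves of unit size forever. The range $\delta>\frac12$ is the usual one in which mass is defined.
\end{rem}

In Lemma \ref{massloss} we show that an admissible metric has a bounded \emph{Bondi mass} $M(u)$ and a \emph{news tensor} $\Xi(u,\theta)$, related by
\begin{equation}\label{loss}
M'(u)=-\frac1{32\pi}\int_{\mathbb S^2}|\Xi|^2\,d\theta .
\end{equation}
We call $g$ \emph{non-radiating} if $\Xi\equiv0$, or equivalently if $M$ is constant.

\subsection{Non-trapping}

Let $\Phi=x^1\partial_2-x^2\partial_1$, and let $D$ be the connection of $g$.

\begin{defn}\label{NT}
Given a radius $R_1$, we say that $g$ is \emph{non-trapping} on $\cM_I$ if one of the following holds.
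\begin{enumerate}[(A)]
\item (Axisymmetry.) $\Lie_\Phi g=0$, and there is $T_0$ such that no null geodesic stays in $\cM_I\cap\{r<R_1\}$ during a $t$-interval longer than $T_0$.
\item (No symmetry.) There is $c_1>0$ such that every null vector $X$ at a point of $\cM_I\cap\{r<R_1\}$ satisfies
\begin{equation}\label{convex}
D^2(r^2)(X,X)+c_1^{-1}|X(r^2)|^2\geqslant c_1|X|^2 .
\end{equation}
\end{enumerate}
We call $T_0$, respectively $c_1$, the non-trapping constant.
\end{defn}

The escape condition in (A) is quantitative non-trapping, as in \cite{Ol}. Condition (B) says in a uniform way that $r$ has no local maximum along a light ray. It is the geometry behind the radial multiplier of Morawetz, and in Schwarzschild it holds outside the photon sphere. The coordinates in $r<R_0$ are arbitrary, so there $r$ stands for any uniformly regular foliation by nested cylinders.

\subsection{Statement of the main results}

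\begin{thm}[Main Theorem]\label{main}
There is a radius $R_1$, depending only on the constants in Assumptions \ref{A1} and \ref{A2}, for which the following statements hold.
\begin{enumerate}[I)]
\item (Dispersion.) Let $g$ be admissible on $\cM_{[0,\infty)}$. Suppose that it is non-trapping, with a fixed constant, on slabs $\cM_I$ with $|I|$ arbitrarily large. Then for every $k$
\begin{equation}\label{disp}
\lim_{u\to\infty}M(u)=0,\qquad \lim_{u_0\to\infty}\ \sup_{u\geqslant u_0}|D^k\Riem|=0 .
\end{equation}
Every sequence of translates $g(t+t_n,x)$ with $t_n\to\infty$ has a subsequence which converges in $C^\infty_{loc}$ to a flat metric on $\R\times\R^3$.
\item (Absence of geons.) An eternal admissible metric which is non-trapping on $\cM_\R$ is flat. In particular this applies to time-periodic metrics.
\item (Uniform lifetime.) For every $\epsilon>0$ there is $T$, depending only on $\epsilon$, the constants in the assumptions and the non-trapping constant, with the following property. If $g$ is admissible and non-trapping on $\cM_{[-T,T]}$, then
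\[
|M(0)|+\sup_{u=0}|\Riem|\leqslant\epsilon .
\]
\end{enumerate}
\end{thm}

Thus an admissible axisymmetric spacetime can keep part of its mass only by confining light for arbitrarily long times.

The theorem is conditional: we do not derive Assumptions \ref{A1} and \ref{A2} from initial data, and they are not meant to cover collapse. The proof uses compactness and gives no explicit rate. We also leave open whether, without symmetry, (B) can be weakened to the escape condition in (A).

\subsection{Comparison with previous literature}

Dispersion for small data is due to Christodoulou--Klainerman \cite{CK}. See \cite{Bi,Sh} for weak decay and \cite{LOW} for the Newman--Unti gauge. Luk--Oh \cite{LO2} proved that large solutions are stable if they are assumed to approach Minkowski space fast enough. For a spherically symmetric scalar field, the late-time behaviour of large solutions was analyzed in \cite{Ch,LO1}. We know of no earlier result which deduces the dispersion of large asymptotically flat vacuum spacetimes in $1+3$ dimensions from bounds that contain no decay in time.

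The linear theory on large time-dependent backgrounds \cite{Ol,OS,MST} requires slow variation. Some restriction of this kind is needed there, since even a non-negative, compactly supported, time-periodic potential can produce exponential growth \cite{CPR}. Our proof uses no linear decay estimate.

That time-periodic vacuum spacetimes should be stationary is a problem going back to Papapetrou \cite{Pa}; see also \cite{BST}. Alexakis--Schlue \cite{AS}, using the Carleman estimates of \cite{ASS}, proved stationarity \emph{near infinity}, for periodic or non-radiating solutions with a full asymptotic expansion. They point to the extension into the interior as a further problem, with trapping as the obstacle. Section \ref{far} follows their two steps, vanishing to infinite order and then unique continuation, but works without an expansion.

The local extension theorems for Killing fields that we use are due to Alexakis, Ionescu and Klainerman \cite{AIK,IK1,IK2}. Closest to our axisymmetric argument are the recent proofs of rigidity for stationary black holes by Radu \cite{Ra}, under non-trapping, and by Alexakis \cite{Al}. They start from a stationary field and extend a rotation, whereas we do the reverse. The use of circularity to control pseudoconvexity in a $1+2$ dimensional quotient appears in both papers, and its link with photon surfaces appears in \cite{Ra}. In place of their maximal domains and convex foliations we use a fan of light rays, and we have to cross the axis. Finally, the passage from a Killing field to zero mass is the classical argument behind Lichnerowicz's theorem on stationary solutions.

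\subsection{Organization of the paper}

Section \ref{prelim} collects the known results that we use. In Section \ref{bondisec} we prove \eqref{loss}, and we show that time derivatives of a non-radiating metric decay as well as space derivatives do. By \eqref{loss}, all late-time limits of a solution are non-radiating and have the same mass. Section \ref{red} uses this and the positive mass theorem to reduce the main theorem to showing that this mass vanishes.

For that purpose it is enough to study a single limit, which we are free to choose. In Section \ref{far} we choose it at random, with respect to a measure invariant under time translation. Then $\partial_t$ becomes a skew-adjoint operator, no cutoffs in time are needed, and almost every limit turns out to be stationary for large $r$. In Section \ref{convexsec} we extend its Killing field inwards under (B), and find that the Komar integral vanishes. In Section \ref{axi} we reach the same conclusion under (A). There we extend the field along light rays issued from a distant point of the axis, and turn these rays until they pass through the centre. The weighted estimates needed in Section \ref{far} are proved in the appendix.

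\subsection{Basic notation}

\begin{itemize}
\item $A\lesssim B$ means $A\leqslant CB$, with $C$ independent of time. The Minkowski metric is $m$. Norms of spacetime tensors are Euclidean norms of their $(t,x^i)$ components.
\item On $r\geqslant R_0$ we write $\psi\in\cS^a$ if $|\partial_u^k\widetilde\partial_x^J\psi|\lesssim r^{a-|J|}$ for all $k,J$. For a tensor this refers to its Cartesian components.
\item $\psi\in\cS^a_k$ means $\partial_u^j\psi\in\cS^{a-j}$ for $0\leqslant j\leqslant k$. Thus $\cS^a_k\cdot\cS^b_k\subset\cS_k^{a+b}$ and $\cS^a_k\subset\cS^{a+1}_{k+1}$.
\item $S^a=\bigcap_k\cS^a_k$. Equivalently, $|\partial_{t,x}^J\psi|\lesssim r^{a-|J|}$ for all $J$.
\end{itemize}

\section{Preliminary Setup}\label{prelim}

\subsection{The null structure equations}

In polar Bondi coordinates $(u,r,\theta^A)$, the gauge \eqref{bondi} reads
\[
g=-f\,du^2-2\,du\,dr+\gamma_{AB}(d\theta^A-b^Adu)(d\theta^B-b^Bdu).
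\]
Let $L=\widetilde\partial_r$, $Y=\partial_u+b^A\partial_A$ and $\Lb=2Y-fL$. The field $L=-Du$ is geodesic, and $(L,\Lb)$ is a null pair normal to the spheres of constant $(u,r)$, with $g(L,\Lb)=-2$. The null second fundamental forms and the torsion are
\begin{equation}\label{defs}
\chi=\tfrac12\Lie_L\gamma,\qquad \chb=\partial_u\gamma+\Lie_b\gamma-f\chi,\qquad \zeta_A=-\tfrac12\gamma_{AB}\,L(b^B).
\end{equation}
The remaining Ricci coefficients are $\eta=-\underline\eta=\zeta$, $\xi=0$, $\omega=0$, $\underline\xi=\nabla f$ and $\underline\omega=\frac12Lf$. Here $\nabla$ is the connection of $\gamma$. We denote the Gauss curvature of $\gamma$ by $K$, use hats for trace-free parts, and set
\[
\mu=K+\tfrac14\tr\chi\tr\chb .
\]
Take the vacuum null structure equations (\cite[Ch.~7]{CK}, \cite[Ch.~3]{KN}) and eliminate the curvature components with the Gauss and Codazzi equations. This gives:
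\begin{subequations}
\begin{align}
L\tr\chi&=-\tfrac12(\tr\chi)^2-|\hch|^2, \label{e1}\\
L\tr\chb&=-\tr\chi\tr\chb-2K-2\dv\zeta+2|\zeta|^2, \label{e2}\\
\Lb\tr\chi&=-\tr\chi\tr\chb-2K+2\dv\zeta+2|\zeta|^2+(Lf)\tr\chi, \label{e3}\\
\Lb\tr\chb&=-\tfrac12(\tr\chb)^2-|\hchb|^2-(Lf)\tr\chb+2\Delta f-4\zeta\cdot\nabla f, \label{e4}\\
\nabla_L\hchb&=-\tfrac12\tr\chi\,\hchb-\tfrac12\tr\chb\,\hch-\nabla\widehat\otimes\zeta+\zeta\widehat\otimes\zeta, \label{e5}\\
\nabla_{\Lb}\zeta&=-\nabla(Lf)+\chi\cdot\nabla f-\chb\cdot\zeta-\tr\chb\,\zeta-\dv\chb+\nabla\tr\chb, \label{e6}\\
\tfrac12L^2f&=-\mu+3|\zeta|^2+\tfrac12\hch\cdot\hchb . \label{e7}
\end{align}
\end{subequations}

\subsection{Killing fields}\label{killing}

A Killing field obeys a linear system $D^2Z=\Riem*Z$, so it is determined by the value of $(Z,DZ)$ at one point. Killing germs can therefore be continued along paths in the same sense as holomorphic germs. If the continuation along a compact path exists, then it is unique, and it also exists along all nearby paths with consistent results. By Gronwall's inequality and Assumption \ref{A1}, $|Z|+|DZ|$ changes by a bounded factor along a path of bounded length. In vacuum the Komar form $\star dZ^\flat$ is closed.

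\begin{thm}[Local extension]\label{IK}
Let $g$ be a smooth vacuum metric near $p$. Let $\varrho$ be a smooth function with $\varrho(p)=0$ and $d\varrho(p)\neq0$, and let $Z$ be a Killing field on $\{\varrho<0\}$.
\begin{enumerate}[i)]
\item (\cite[Theorem 1.2]{IK1}.) If $D^2\varrho(X,X)<0$ for all null $X\neq0$ at $p$ with $X\varrho=0$, then $Z$ extends as a Killing field to a neighborhood of $p$.
\item (\cite{AIK}, \cite[Theorem 2.4]{IK2}; see also \cite[Proposition 1.1]{Al}.) Suppose that $\Phi$ is a Killing field with $\Phi(p)\neq0$, $\Phi\varrho=0$ and $[\Phi,Z]=0$. Then it suffices to assume the inequality for those $X$ which are also orthogonal to $\Phi$, and the extension commutes with $\Phi$.
\end{enumerate}
\end{thm}

\subsection{The positive mass theorem}

\begin{thm}[\cite{SY,Wi}; for this decay rate see {\cite[Theorem 1.2]{BC}}]\label{PMT}
Let $(h,k)$ be smooth vacuum initial data on $\R^3$. Assume $h_{ij}-\delta_{ij}=O(r^{-\delta})$ and $k_{ij}=O(r^{-1-\delta})$ for some $\delta>\frac12$, with each derivative gaining a factor $r^{-1}$. If the ADM energy vanishes, then the data are those of a spacelike hypersurface in Minkowski space.
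\end{thm}

\section{Bondi Coordinates}\label{bondisec}

In this section $g$ is admissible, and all bounds depend only on the constants in the assumptions. Let $\gamma_0$ be the round metric of radius $r$, and put $y=\tr\chb+2/r$. By \eqref{bondi} and \eqref{defs},
\begin{equation}\label{apriori}
f-1,\ b,\ \gamma-\gamma_0,\ y,\ \hchb\in\cS^{-\delta},\qquad
\chi-\gamma/r,\ \zeta\in\cS^{-1-\delta},\qquad K-r^{-2}\in\cS^{-2-\delta}.
\end{equation}

\subsection{The mass loss formula}

\begin{lem}[Bondi mass]\label{massloss}
We have $y\in\cS^{-1-\delta}$, and there is a tensor $\Xi(u,\theta)\in\cS^0$ with $r\hchb-\Xi\in\cS^{-\delta}$. Moreover there is a bounded function $M(u)$ which satisfies \eqref{loss} and
\begin{equation}\label{hawking}
\mathfrak m(u,r):=\frac{r}{8\pi}\oint\mu\,dA_\gamma=M(u)+O(r^{1-2\delta}).
\end{equation}
\end{lem}

\begin{proof}
\step{1}{The incoming expansion} By \eqref{apriori}, equation \eqref{e2} has the form
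\[
L(r^2y)\in\cS^{-1-\delta}\cdot r^2y+\cS^{-\delta}.
\]
Integrating outwards from $R_0$ gives $y\in\cS^{-2\delta}$. Since $1-3\delta<-\delta$, a second integration gives $y\in\cS^{-1-\delta}$. Hence $\mu\in\cS^{-2-\delta}$.

\step{2}{The news} On Cartesian components, $\nabla_L-L$ is multiplication by terms of the type $\chi-\gamma/r$. So \eqref{e5} has the form
\begin{equation}\label{shear}
L(r\hchb)=A_1\cdot r\hchb+A_2,\qquad A_1,A_2\in\cS^{-1-\delta},
\end{equation}
where $A_1,A_2$ are built from $\gamma,\chi,y,\zeta$ and $\nabla\zeta$. The right side lies in $\cS^{-2\delta}$, which is integrable in $r$. Thus $r\hchb\in\cS^0$, and it has a limit $\Xi$. The right side now lies in $\cS^{-1-\delta}$, so $r\hchb-\Xi\in\cS^{-\delta}$.

\step{3}{The mass} Let $Q=\oint\mu$. By Gauss--Bonnet, $Q=4\pi+\frac14\oint\tr\chi\tr\chb$. Equations \eqref{e1}--\eqref{e4} give
\begin{align*}
B&:=(L+\tr\chi)(\tr\chi\tr\chb)=-2\mu\tr\chi-\tr\chb|\hch|^2+2\tr\chi(|\zeta|^2-\dv\zeta),\\
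\underline B&:=(\Lb+\tr\chb)(\tr\chi\tr\chb)=-2\mu\tr\chb-\tr\chi|\hchb|^2+2\tr\chb(|\zeta|^2+\dv\zeta)+2\tr\chi(\Delta f-2\zeta\cdot\nabla f).
\end{align*}
We have $\partial_rQ=\frac14\oint B$. Since $2Y=\Lb+fL$, we also have $\partial_uQ=\frac18\oint(\underline B+fB)$. Each of $\tr\chi$, $f\tr\chi$ and $-\tr\chb$ equals $2/r+O(r^{-1-\delta})$, and $\dv\zeta$, $\Delta f$ have integral zero. Therefore
\[
\partial_rQ=-\frac Qr+O(r^{-1-2\delta}),\qquad
\partial_uQ=-\frac1{4r}\int_{\mathbb S^2}|\Xi|^2d\theta+O(r^{-1-\delta}).
\]
The first identity says that $\partial_r\mathfrak m=O(r^{-2\delta})$. As $\mathfrak m(u,R_0)$ is bounded, this proves \eqref{hawking} with $M$ bounded. The second identity gives \eqref{loss}.
\end{proof}

\subsection{Asymptotic estimates for non-radiating metrics}

\begin{lem}[Symbol bounds]\label{symbol}
If $g$ is non-radiating then $g-m\in S^{-\delta}$.
\end{lem}

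\begin{proof}
We prove by induction on $k$ that
\[
f-1,\ b,\ \gamma-\gamma_0\in\cS_k^{-\delta},\qquad y,\ \hchb\in\cS_k^{-1-\delta}.
\]
The case $k=0$ is Lemma \ref{massloss} with $\Xi=0$. Assume the claim for $k$. We improve the unknowns one at a time.

First, \eqref{defs} gives $\partial_u\gamma=\hchb+\frac12y\gamma+(f\chi-\gamma/r)-\Lie_b\gamma\in\cS_k^{-1-\delta}$. So $\gamma-\gamma_0\in\cS_{k+1}^{-\delta}$, and consequently $\chi-\gamma/r\in\cS^{-1-\delta}_{k+1}$ and $K-r^{-2}\in\cS^{-2-\delta}_{k+1}$.

Next, substitute $\Lb=2\partial_u+2b-fL$ in \eqref{e4} and \eqref{e6}. The terms $-2/r^2$ on the two sides of \eqref{e4} cancel, and we obtain $\partial_uy,\partial_u\zeta\in\cS_k^{-2-\delta}$. So $y,\zeta\in\cS^{-1-\delta}_{k+1}$. Integrating $L(b^A)=-2\gamma^{AB}\zeta_B$ from infinity gives $b\in\cS^{-\delta}_{k+1}$.

The coefficients in \eqref{shear} now lie in $\cS_{k+1}^{-1-\delta}$, while $r\hchb\in\cS_k^{-\delta}\subset\cS_{k+1}^{1-\delta}$. Integrating from infinity gives $r\hchb\in\cS_{k+1}^{1-2\delta}$. Doing so once more gives $r\hchb\in\cS_{k+1}^{-\delta}$.

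Finally, \eqref{e7} gives $L^2f\in\cS_{k+1}^{-2-\delta}$. Two integrations from infinity yield $f-1\in\cS_{k+1}^{-\delta}$.
\end{proof}

\begin{lem}[ADM and Komar mass]\label{masses}
Let $g$ be eternal and non-radiating, with Bondi mass $M$.
\begin{enumerate}[I)]
\item If $M=0$ then $g$ is flat.
\item If $Z=\partial_t$ is Killing for large $r$, then the integral of $\star dZ^\flat$ over a large sphere is $\pm8\pi M$.
\end{enumerate}
\end{lem}

\begin{proof}
\Part{1}{The ADM energy} By Lemma \ref{symbol}, every slice $t=const$ has the decay required in Theorem \ref{PMT}. Let $G$ be the Einstein tensor of the slice and $\nu$ the unit normal of its coordinate spheres. The ADM energy equals $-\lim\frac r{8\pi}\oint G(\nu,\nu)$; see \cite{MT}. If $H$ is the mean curvature of these spheres in the slice, then
\[
G(\nu,\nu)=-K+\tfrac14H^2+O(r^{-2-2\delta}),\qquad \tr\chi\tr\chb=-H^2+O(r^{-2-2\delta}),
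\]
where the first identity is the Gauss equation. By \eqref{hawking} the ADM energy is $M$. If it vanishes, Theorem \ref{PMT}, the Gauss--Codazzi equations and \eqref{eve} show that $\Riem=0$ along the slice.

\Part{2}{The Komar integral} Up to sign, the integral is
\[
\oint dZ^\flat(L,Y)=\oint\big(-Lf+\gamma_{AB}b^AL(b^B)\big)=-r^2\int_{\mathbb S^2}Lf\,d\theta+O(r^{1-2\delta}).
\]
By \eqref{e7} and \eqref{hawking}, $\int L^2f\,d\theta=-16\pi Mr^{-3}+O(r^{-2-2\delta})$. Integrating from infinity, $r^2\int Lf\,d\theta\to8\pi M$. The Komar integral does not depend on $r$, so the claim follows.
\end{proof}

\section{Preliminary Reduction}\label{red}

The main theorem is a consequence of the following rigidity statement.

\begin{thm}\label{rigid}
There is a radius $R_1$, depending only on the constants in the assumptions, such that every eternal, non-radiating, non-trapping admissible metric has $M=0$.
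\end{thm}

\begin{proof}[Proof of Theorem \ref{main}, given Theorem \ref{rigid}]
Consider a sequence of admissible metrics on slabs which exhaust $\R\times\R^3$. A subsequence converges in $C^\infty_{loc}$ to an eternal admissible metric. The Bondi masses converge, because the error in \eqref{hawking} is uniform. Non-trapping with a fixed constant passes to the limit: for (B) because the null cones converge, and for (A) because a null geodesic segment in the open set $\{r<R_1\}$ persists under small perturbations. Note also that $|D^k\Riem|\lesssim r^{-\delta}$ by \eqref{bondi}. So the statements about curvature only need to be checked for bounded $r$.

\Part{1}{Statement II} The function $M(u)$ is bounded and monotone. A limit of translates $g(t+t_n,x)$ with $t_n\to\pm\infty$ has constant mass $M(\pm\infty)$, so it is non-radiating. Theorem \ref{rigid} gives $M(\pm\infty)=0$. Hence $M\equiv0$, and $g$ is flat by Lemma \ref{masses}.

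\Part{2}{Statement III} If it failed, counterexamples with $T\to\infty$ would have a limit which contradicts II.

\Part{3}{Statement I} By III, $M$ tends to zero along the midpoints of the given intervals. By monotonicity, $M(u)\to0$. Every limit of translates with $t_n\to\infty$ therefore has $M\equiv0$, and is flat by Lemma \ref{masses}. This implies \eqref{disp}.
\end{proof}

It remains to prove Theorem \ref{rigid}.

\section{Stationarity Near Infinity}\label{far}

Given an eternal non-radiating admissible metric, let $\cK$ be the closure of its time translates in $C^\infty_{loc}$. This is a compact metrizable space. Its members are non-radiating, have the same mass, and inherit the non-trapping property.

\begin{thm}\label{stat}
There is a radius $R_*$, depending only on the constants in the assumptions, such that $\cK$ contains a metric with $\partial_tg=0$ on $\{r>R_*\}$.
\end{thm}

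By Lemma \ref{symbol} we may enlarge $R_*$ so that, for $r\geqslant R_*$, the field $\partial_t$ is uniformly timelike and
\begin{equation}\label{farconvex}
D^2(r^2)(X,X)\geqslant\tfrac12|X|^2\quad\text{for all null }X .
\end{equation}
We then set $R_1=R_*+2$. By Lemma \ref{masses}, Theorem \ref{rigid} follows once we show that the metric given by Theorem \ref{stat} has vanishing Komar integral. That is done in Sections \ref{convexsec} and \ref{axi}. We now prove Theorem \ref{stat}.

\subsection{A wave--transport system}

In this section we use $(t,x^i)$ coordinates, in which $L=\partial_t+\partial_r$. The Christoffel symbols lie in $S^{-1-\delta}$. Integrating from infinity, we obtain a unique coframe $e^a$ which is parallel along $L$ and satisfies $e^a-dx^a\in S^{-\delta}$. It is orthonormal. Let $\omega^a{}_b\in S^{-1-\delta}$ be its connection forms, and let $W\in S^{-2-\delta}$ be the frame components of the curvature.

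We have $\omega^a{}_b(L)=0$. The functions $\ell^a=e^a(L)$ are constant along $L$, so $\ell=(1,x/r)$. Contracting Cartan's structure equations with $L$ gives
\begin{equation}\label{cartan}
\Lie_Le^a=d\ell^a+\omega^a{}_b\,\ell^b,\qquad \Lie_L\omega^a{}_b=W^a{}_{bcd}\,\ell^ce^d .
\end{equation}
In vacuum $D^\alpha D_\alpha\Riem=\Riem*\Riem$. With $\Box_g$ the scalar wave operator, this becomes
\[
\Box_gW=\omega*\partial W+(\partial\omega+\partial e*\omega+\omega*\omega+W)*W,
\]
where $*$ denotes products whose coefficients are smooth functions of $e$.

Denote $\partial_t$ by a dot. It commutes with $L$, and $\dot\ell=0$. Set
\[
V=(r^{-2}\dot e,\ r^{-1}\partial\dot e,\ r^{-1}\dot\omega,\ \partial\dot\omega).
\]
Differentiate the equations above in $t$, and differentiate \eqref{cartan} once more in any direction. Using the symbol bounds we find
\begin{align}
r^2|\Box_g\dot W|&\lesssim r^{-\delta}\big(|\dot W|+r|\partial\dot W|+|V|\big), \label{wave}\\
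r|LV|&\lesssim|\dot W|+r|\partial\dot W|+|V| . \label{transport}
\end{align}

\subsection{An invariant measure}

By the Krylov--Bogolyubov theorem, $\cK$ carries a probability measure $\mathbb P$ which is invariant under time translation. A \emph{field} will mean a function $\psi_g(t,x)$ on $r\geqslant R_0$ with three properties: it depends continuously on $g\in\cK$, it lies in some $S^a$ uniformly in $g$, and it is translated in time when $g$ is. The components of $g,e,\omega,W$ and their derivatives are fields.

We identify a field with its values at $t=0$. Then $\partial_t$ acts as the skew-adjoint generator of the unitary group of translations on $L^2(\mathbb P)$. Put
\[
\|\psi\|_r^2=\int_\cK\int_{\mathbb S^2}|\psi_g(0,r\theta)|^2\,d\theta\,d\mathbb P,\qquad
\ord\psi=\sup\{a:\|\psi\|_r\lesssim r^{-a}\}.
\]
All derivatives of a field are polynomially bounded. So we may interpolate, using the Gagliardo--Nirenberg inequalities on dyadic shells and the spectral theorem for $\partial_t$. This gives
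\begin{equation}\label{interp}
\ord\partial\psi\geqslant\ord\psi+1 .
\end{equation}
It also shows that $\ord\psi$ does not change if the decay is measured in $L^2(dr/r)$ instead of pointwise.

Since $\partial_t|\psi|^2$ has mean zero, we have
\begin{equation}\label{Lnorm}
\big|\partial_r\|\psi\|_r\big|\leqslant\|L\psi\|_r .
\end{equation}
For a one-form $\alpha$, the Cartesian components satisfy $|L\alpha-\Lie_L\alpha|\leqslant|\alpha|/r$. Hence $\partial_r(r\|\alpha\|_r)\geqslant-r\|\Lie_L\alpha\|_r$. Integrating from infinity,
\begin{equation}\label{oneform}
\ord\alpha\geqslant\ord\Lie_L\alpha-1,\qquad\text{provided }\ord\alpha>1\text{ and }\ord\Lie_L\alpha>2 .
\end{equation}

\subsection{Vanishing to infinite order}

\begin{lem}\label{gain}
Let $\psi$ be the time derivative of a field, and suppose $\ord\Box_m\psi>\frac52$. Then $\ord\psi\geqslant\ord\Box_m\psi-2$.
\end{lem}

\begin{proof}
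Let $\psi_\epsilon$ be the spectral projection of $\psi$ to $\{|i\partial_t|>\epsilon\}$. The projection is a contraction, and it commutes with $\partial_x$ and $\Box_m$. For every $k$ we have $\|\psi_\epsilon\|_r\leqslant\epsilon^{-k}\|\partial_t^k\psi\|_r$, and each $\partial_t$ gains a power of $r$. So $\psi_\epsilon$ and its derivatives decay faster than any power of $r$.

We may therefore apply \eqref{flatcarl} to $r^{1/2}\psi_\epsilon$, cut off near $r=R_0$. This gives
\[
\int r^{2\beta+1}\|\psi_\epsilon\|_r^2\,\frac{dr}r\lesssim1+\int r^{2\beta+5}\|\Box_m\psi\|_r^2\,\frac{dr}r
\]
uniformly in $\epsilon$, for every $\beta>0$ with $\beta-\frac12\notin\mathbb Z$. The right side is finite if $\beta+\frac52<\ord\Box_m\psi$. Since $\psi$ lies in the range of $\partial_t$, it is orthogonal to the kernel of $\partial_t$. Hence $\psi_\epsilon\to\psi$ as $\epsilon\to0$, and the lemma follows.
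\end{proof}

\begin{lem}\label{infinite}
The fields $\dot e,\dot\omega,\dot W$ have infinite order.
\end{lem}

\begin{proof}
Let $a=\ord\dot e\geqslant1+\delta$, and suppose that $a<\infty$. Since $\omega$ and $W$ are differential expressions in $e$, \eqref{interp} gives $\ord\dot\omega\geqslant a+1$, $\ord\dot W\geqslant a+2$ and $\ord V\geqslant a+2$. By \eqref{wave}, \eqref{interp} and Lemma \ref{symbol},
\[
\ord\Box_m\dot W\geqslant a+4+\delta .
\]
Lemma \ref{gain} gives $\ord\dot W\geqslant a+2+\delta$. By \eqref{cartan}, $\Lie_L\dot\omega$ is a sum of terms $\dot W\ell e$ and $W\ell\dot e$, so it has order at least $a+2+\delta$. Then \eqref{oneform} gives $\ord\dot\omega\geqslant a+1+\delta$. Finally $\Lie_L\dot e=\dot\omega\ell$, so \eqref{oneform} gives $\ord\dot e\geqslant a+\delta$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{stat}}

We use the notation of the appendix, in which $s=\log r$ and $\varphi=s+e^{-\delta s/2}$. Let $s_1$ be given by Lemma \ref{carl}, and let $\|\cdot\|_*$ be the norm of $\mathcal H$ restricted to $s\geqslant s_1+1$.

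Write $v(s)=\|V\|_r$ and $w(s)=\|(\dot W,r\partial\dot W)\|_r$. By \eqref{transport} and \eqref{Lnorm}, $|v'|\leqslant C(v+w)$. Lemma \ref{infinite} allows us to integrate from infinity:
\begin{equation}\label{vw}
v(s)\leqslant C\int_s^\infty e^{C(s'-s)}w(s')\,ds' .
\end{equation}
Since $\varphi'\geqslant\frac12$, Young's inequality gives, for large $\beta$,
\[
\|e^{\beta\varphi}r^{\frac12-\delta}V\|_*\lesssim\|e^{\beta\varphi}r^{\frac12-\delta}(\dot W,r\partial\dot W)\|_* .
\]
Now apply \eqref{curvedcarl} to $r^{1/2}\dot W$ times a cutoff which vanishes for $s\leqslant s_1$ and equals one for $s\geqslant s_1+1$. This is justified by Lemma \ref{infinite}. Using \eqref{wave} and the last estimate,
\[
\beta^{\frac12}\|e^{\beta\varphi}r^{\frac12-\frac\delta4}(\dot W,r\partial\dot W)\|_*\lesssim\|e^{\beta\varphi}r^{\frac12-\delta}(\dot W,r\partial\dot W)\|_*+e^{\beta\varphi(s_1+1)} .
\]
Absorb the first term on the right and let $\beta\to\infty$. We get $w=0$ for $s>s_1+1$, and then $v=0$ there by \eqref{vw}. So for almost every $g$ we have $\dot e=0$ on $\{t=0,\ r>R_*\}$, where $R_*=e^{s_1+1}$. By invariance of $\mathbb P$ the same holds at all rational times, and by continuity at all times. \qed

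\section{The Convex Case}\label{convexsec}

Let $g$ be the metric given by Theorem \ref{stat}, and assume (B). We show that its Komar integral vanishes.

Set $F=r^2-\epsilon(1+t^2)^{1/2}$. If $X$ is null and $XF=0$, then $|X(r^2)|\leqslant\epsilon|X|$. For all small $\epsilon$, \eqref{convex} therefore gives $D^2F(X,X)\geqslant\frac12c_1|X|^2$ for such $X$ on $r\leqslant R_*$.

Let $\mathcal O$ be the set of points with $x\neq0$ to which $\partial_t$ can be continued from $\{r>R_*\}$ along a radial segment of constant $t$. By Section \ref{killing}, $\mathcal O$ is open and carries a Killing field $Z$. We claim that it contains the compact set $\{F\geqslant\epsilon,\ r\leqslant R_*\}$. If not, choose a point $p$ in this set and outside $\mathcal O$ at which $F$ is largest. Then $dF(p)\neq0$ and $\{F>F(p)\}\subset\mathcal O$. Theorem \ref{IK}.i, with $\varrho=F(p)-F$, extends $Z$ across $p$. Since $F$ increases with $r$, this shows that $p\in\mathcal O$, a contradiction.

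In particular $Z$ is defined near $\{t=0,\ r^2\geqslant2\epsilon\}$. There $|DZ|$ is bounded independently of $\epsilon$, by Section \ref{killing}. The Komar integral can be computed on the sphere $r^2=2\epsilon$, so it is $O(\epsilon)$. Letting $\epsilon\to0$ proves Theorem \ref{rigid} in case (B). \qed

\section{The Axisymmetric Case}\label{axi}

Let $g$ be the metric given by Theorem \ref{stat}, and assume (A). Now no convex foliation is available. The Killing field will produce the convex surfaces needed to extend it.

\subsection{The quotient}

Let $\Pi=\{x^2=0\}$, and let $\cA=\{x^1=x^2=0\}\subset\Pi$ be the axis. On $\Pi$ we have $\Phi=x^1\partial_2$. The Lorentzian metric
\[
\gb=\big(g-g_{22}^{-1}\,g(\partial_2,\cdot)\otimes g(\partial_2,\cdot)\big)\big|_{\Pi}
\]
is smooth, with the same kind of uniform bounds as $g$. On each half of $\Pi\setminus\cA$ it is the quotient metric of $g$ by the rotations. The reflection $\iota:x^1\mapsto-x^1$, induced by rotation through $\pi$, is an isometry of $\gb$. The geodesics of $\gb$ are the projections of the geodesics of $g$ orthogonal to $\Phi$; a projection passes to the other half of $\Pi$ when it crosses $\cA$. We denote the connection of $\gb$ by $\Db$.

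By (A), \eqref{farconvex} and conservation of energy in $r>R_*$, we have:
\begin{equation}\label{escape}
\text{for each $R$, a null geodesic of $\gb$ stays in $\{r\leqslant R\}$ only for a uniformly bounded time.}
\end{equation}

A \emph{germ} at a point of $\Pi$ will mean the germ there of a Killing field of $g$ which commutes with $\Phi$. A \emph{section} over an open subset of $\Pi$ is a family of germs which locally come from a single field.

\begin{lem}[Local extension in the quotient]\label{local}
Let $\varrho$ be smooth near $p\in\Pi$, with $\varrho(p)=0$ and $d\varrho(p)\neq0$. Assume that $\Db^2\varrho(X,X)<0$ for all $\gb$-null $X\neq0$ at $p$ with $X\varrho=0$. If $p\in\cA$, assume also that $d\varrho$ does not vanish on $T_p\cA$. Then every section over $\{\varrho<0\}$ extends to a neighborhood of $p$.
\end{lem}

\begin{proof}
For $p\notin\cA$ this is Theorem \ref{IK}.ii. Let $p\in\cA$, and write $\varrho=\varrho_e+x^1\varrho_o$ with $\varrho_e,\varrho_o$ even in $x^1$. These two functions extend to smooth, rotationally invariant functions on spacetime. Let $d$ denote the Euclidean distance to the axis.

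In a small box around $p$, the sets $\{\varrho<0\}$ and $\{\varrho\circ\iota<0\}$ are subgraphs in a common direction tangent to $\cA$. Their intersection is therefore connected, and it meets $\cA$. The section and its rotation through $\pi$ agree on $\cA$, hence on the whole intersection. So the rotations of the section define a single Killing field on the spacetime region $\{\varrho_e<d|\varrho_o|\}$.

Let $G=\varrho_e-Ad^2$, where $A=0$ if $\varrho_o(p)=0$, and $A$ is large otherwise. Near $p$ the set $\{G<0\}$ lies in this region, and $dG(p)\neq0$. We check the hypothesis of Theorem \ref{IK}.i for $G$. Let $X\neq0$ be null at $p$ with $XG=0$. After a rotation $X\in T_p\Pi$, and then
\[
D^2G(X,X)=\tfrac12\Db^2\varrho(X,X)+\tfrac12\Db^2\varrho(\iota X,\iota X)-2A(X^1)^2 .
\]
If $\varrho_o(p)=0$, then both $X$ and $\iota X$ annihilate $\varrho$, so this is negative. If $\varrho_o(p)\neq0$, the same argument applies when $X^1=0$. By compactness the expression is then negative for all such $X$ once $A$ is large. So the field extends across $p$. By connectedness, the extension commutes with $\Phi$ and agrees with the given section.
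\end{proof}

\subsection{A fan of light rays}

Let $p_\tau=(\tau,0,0,R_*+1)\in\cA$. The future null vectors $k\in T_{p_\tau}\Pi$ with $\gb(k,\partial_t)=-1$ form a circle which does not depend on $\tau$. Parametrize the half with $k^1\geqslant0$ by $\lambda\in[0,\pi]$, so that $k_0$ points outwards along the axis and $k_\pi$ points inwards. Let $\sigma\mapsto\Gamma_\lambda(\tau,\sigma)$ be the $\gb$-geodesic issued from $p_\tau$ with velocity $k_\lambda$.

By (A), each of these rays reaches $r=R_1$ within time $T_0$. Until then $|\partial_\sigma\Gamma_\lambda|$ is comparable to one, by Gronwall's inequality. Afterwards $r$ increases by \eqref{farconvex}, and the energy of the ray is conserved. So there is $\sigma_*$ such that $r>R_1$ for $\sigma\geqslant\sigma_*-2$, for all $\tau$ and $\lambda$. On $0\leqslant\sigma\leqslant\sigma_*$, the map $\Gamma_\lambda(\tau,\sigma)-(\tau,0)$ is uniformly bounded together with all its derivatives.

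Fix a compact interval $J\subset(0,\pi)$. Since $\iota$ is an isometry, the rays satisfy $|\partial_\sigma^2x^1|\lesssim|x^1|+|\partial_\sigma x^1|$. Hence
\begin{equation}\label{transversal}
|x^1|+|\partial_\sigma x^1|\geqslant c_J>0\qquad\text{for }\lambda\in J,\ 0\leqslant\sigma\leqslant\sigma_* .
\end{equation}

We call $\lambda$ \emph{good} if, for every $\tau$, the germ of $\partial_t$ at $p_\tau$ can be continued along $\Gamma_\lambda(\tau,\cdot)$ up to $\sigma_*-2$, and is again the germ of $\partial_t$ there. It then continues along the whole ray. We denote the continuation by $Z$. Small values of $\lambda$ are good, because those rays stay in $r>R_*$.

\begin{lem}[Geometry of a good sheet]\label{sheet}
Let $\lambda$ be good. Then $\Gamma_\lambda$ is a totally umbilic immersion of $\R\times[0,\sigma_*]$ in $(\Pi,\gb)$. The induced metric is
\[
-n(\sigma)\,d\tau^2-2\,d\tau\,d\sigma,
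\]
and $n\geqslant c>0$ with $c$ independent of $\lambda$.
\end{lem}

\begin{proof}
\step{1}{The induced metric} The projection $\overline Z$ of $Z$ along $\partial_2$ is a Killing field of $\gb$. It is therefore a Jacobi field along each ray. It agrees with $\partial_\tau\Gamma_\lambda$ for small $\sigma$, hence for all $\sigma$. With $k=\partial_\sigma\Gamma_\lambda$, the quantity $\gb(\overline Z,k)$ is conserved and equals $-1$. The function $n=-\gb(\overline Z,\overline Z)$ is constant along $\overline Z$. This gives the form of the metric, and shows that $\Gamma_\lambda$ is an immersion.

\step{2}{The second fundamental form} In vacuum the two scalars $\star(\Phi^\flat\wedge Z^\flat\wedge d\Phi^\flat)$ and $\star(\Phi^\flat\wedge Z^\flat\wedge dZ^\flat)$ are locally constant. This is the circularity theorem of Papapetrou; see \cite[\S7.1]{Wa}. Both vanish at $p_\tau$, where $\Phi=0$, so they vanish for every continued germ. The form $\vartheta=\gb(\overline Z,\cdot)$ lifts to $Z^\flat-g(Z,\Phi)g(\Phi,\Phi)^{-1}\Phi^\flat$, and it follows that $\vartheta\wedge d\vartheta=0$. Evaluate this identity on $\overline Z$, $k$ and the normal of the sheet. For the second fundamental form $\mathrm{II}$ we get
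\[
\gb(\overline Z,\overline Z)\,\mathrm{II}(k,\overline Z)=\gb(k,\overline Z)\,\mathrm{II}(\overline Z,\overline Z).
\]
Also $\mathrm{II}(k,k)=0=\gb(k,k)$. So $\mathrm{II}$ is a multiple of the induced metric.

\step{3}{No superradiance} This step follows the idea in \cite[\S2.3]{Ol} that non-trapping keeps a time translation timelike. The second family of null curves of the sheet solves $d\sigma/d\tau=-n/2$. By Step 2, these curves are unparametrized null geodesics of $\gb$. Suppose that $n>0$ on $[0,\sigma_1]$, and follow such a curve to the future from $\sigma_1$. It stays in a bounded range of $r$ until it reaches $\sigma=0$. By \eqref{escape}, it does so within a bounded $\tau$-interval. Along the curve $|dn/d\tau|\lesssim n$, so $n(\sigma_1)\gtrsim n(0)\gtrsim1$. The lower bound on all of $[0,\sigma_*]$ follows by continuity.
\end{proof}

A priori, $Z$ is only defined in some neighborhood of a good sheet. The next lemma shows that this neighborhood has a definite size.

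\begin{lem}[Uniform thickness]\label{thick}
There is $\rho=\rho(J)>0$ with the following property. For every good $\lambda\in J$, every $\tau$ and every $\sigma\leqslant\sigma_*-2$, the germ $Z$ at $\Gamma_\lambda(\tau,\sigma)$ extends to a section over the Euclidean ball of radius $\rho$ in $\Pi$ about that point.
\end{lem}

\begin{proof}
Pull $\gb$ back by the normal exponential map of the sheet. This gives coordinates $(\tau,\sigma,z)$ with $|z|\leqslant z_0$, in which $\gb=dz^2+\gb_z$. The number $z_0$ and all bounds are uniform. We work in these coordinates, so self-intersections of the sheet play no role. Choose $z_0$ and $\sigma_0>0$ so small that $\{\sigma\leqslant\sigma_0\}$ is mapped into $\{r>R_*\}$.

\step{1}{A family of convex surfaces} Fix $\tau_0$ and set
\[
\psi=e^{-\Lambda\sigma}-e^{-\Lambda\sigma_*}\big(1+(\tau-\tau_0)^2\big)^{\frac12},\qquad \varrho_a=z-a\psi .
\]
The set $\{\psi\geqslant0,\ \sigma\geqslant0\}$ is compact and lies in $\{\sigma\leqslant\sigma_*\}$. We claim that $\varrho_a$ satisfies the hypotheses of Lemma \ref{local} wherever $z=a\psi>0$, provided that $\Lambda$ is large and $0<a\leqslant a_0(\Lambda,J)$.

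Let $X$ be null with $|X|=1$ and $X\varrho_a=0$. Then $|Xz|\lesssim a\Lambda e^{-\Lambda\sigma}$. The null directions of the sheet are $\partial_\sigma$ and $\partial_\tau-\frac n2\partial_\sigma$, and $n\geqslant c$. So $|X\sigma|\gtrsim1$ when $a$ is small, and therefore
\[
\Db^2\psi(X,X)\geqslant(c'\Lambda^2-C\Lambda)\,e^{-\Lambda\sigma}.
\]
Because the sheet is umbilic, $\Db^2z=\frac12\partial_z\gb_z=\kappa\,\gb_z+O(|z|)$ with $\kappa$ bounded. Since $\gb_z(X,X)=-(Xz)^2$, this gives
\[
|\Db^2z(X,X)|\lesssim|z|+(Xz)^2\lesssim a(1+a\Lambda^2)\,e^{-\Lambda\sigma}.
\]
Thus $\Db^2\varrho_a(X,X)<0$ if we first take $\Lambda$ large and then $a_0$ small.

It remains to check the condition on the axis. If $d\varrho_a$ vanished on $T\cA$ at some point of $\cA$, then $d\varrho_a=c''dx^1$ there. Evaluating on $\partial_\sigma$ and using \eqref{transversal} gives $|c''|\lesssim a\Lambda/c_J$. Evaluating on $\partial_z$ gives $|c''|\gtrsim1$. For small $a_0$ these are incompatible. This proves the claim.

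\step{2}{The sweep} Let $\mathcal O$ be the set of points $(\tau,\sigma,z)$ to which $Z$ can be continued from $(\tau,\sigma,0)$ along the $z$-direction. It is open, carries a section, and contains $\{z=0\}$ and $\{\sigma\leqslant\sigma_0\}$. Suppose that the compact set $\{0\leqslant z\leqslant a\psi\}$ is not contained in $\mathcal O$ for some $a\leqslant a_0$. Take the least such $a$, and a point $q$ of this set outside $\mathcal O$. At $q$ we have $z=a\psi>0$ and $\sigma>\sigma_0$, and near $q$ the set $\{\varrho_a<0\}$ lies in $\mathcal O$. Lemma \ref{local} then gives $q\in\mathcal O$, a contradiction.

For $\tau=\tau_0$ and $\sigma\leqslant\sigma_*-1$, the function $\psi$ has a uniform positive lower bound. The number $\tau_0$ was arbitrary, and the same argument applies with $-z$ in place of $z$. So $\mathcal O$ contains a set $\{\sigma\leqslant\sigma_*-1,\ |z|\leqslant z_1\}$ with $z_1$ uniform. Near $\sigma=0$ we simply have $Z=\partial_t$. The lemma now follows from the inverse function theorem.
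\end{proof}

\subsection{Proof of Theorem \ref{rigid} in case (A)}

\step{1}{Every $\lambda\in(0,\pi)$ is good} Let $\lambda\in J$ be good. If $|\lambda'-\lambda|$ is smaller than a constant depending only on $J$, then
\[
|\Gamma_{\lambda'}(\tau,\sigma)-\Gamma_\lambda(\tau,\sigma)|<\rho/2\qquad\text{for all }\tau\text{ and }\sigma\leqslant\sigma_* .
\]
The sections of Lemma \ref{thick} then continue $Z$ along the new rays, and the last of these sections is $\partial_t$. So $\lambda'$ is good. Small values of $\lambda$ are good and $J$ is arbitrary, which proves the claim.

\step{2}{The Komar potential} The one-form $\alpha=i_\Phi\star dZ^\flat$ is closed, because $\star dZ^\flat$ is closed and invariant under rotations. It satisfies $|\alpha|\lesssim|\Phi||DZ|$. The spacetime region $\{r>R_*\}$ is simply connected, so there $\alpha=dU$. The function $U$ takes constant values $U_+$ and $U_-$ on the northern and southern parts of the axis. Integrating first along the orbits of $\Phi$, we see that the Komar integral equals $\pm2\pi(U_+-U_-)$.

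For $\lambda\in(0,\pi)$ we have
\begin{equation}\label{potential}
\int_{\Gamma_\lambda(0,[0,\sigma_*])}\alpha=U\big(\Gamma_\lambda(0,\sigma_*)\big)-U_+ .
\end{equation}
Indeed, this is clear for small $\lambda$. By Step 1 and Stokes' theorem, the difference of the two sides is locally constant in $\lambda$.

\step{3}{The limit $\lambda\to\pi$} The rays converge to $\Gamma_\pi(0,\cdot)$, which lies in $\cA$. The plane $\cA$ has two families of null curves. The future direction of the family containing this ray points inwards on the whole northern end, so the ray escapes through the southern end. The right side of \eqref{potential} therefore tends to $U_--U_+$. On the left side, $|DZ|$ is bounded uniformly in $\lambda$ by Section \ref{killing}, while $\Phi\to0$ uniformly along the rays. Hence $U_-=U_+$. The Komar integral vanishes, and $M=0$ by Lemma \ref{masses}. This completes the proof of Theorem \ref{rigid}, and with it the proof of Theorem \ref{main}. \qed

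\section{Appendix: Weighted $L^2$ Estimates at Infinity}

Let $s=\log r$ and $\mathcal H=L^2(\cK\times\R\times\mathbb S^2,\ d\mathbb P\,ds\,d\theta)$, with norm $\|\cdot\|$. Let $\cZ$ denote the family consisting of $\partial_s$, $r\partial_t$ and the three rotations. These operators are skew-symmetric on $\mathcal H$, span a Lie algebra, and preserve each $S^a$. We consider $\Psi\in\mathcal H$ which vanish for $r\leqslant R_0$ and satisfy $r^k\cZ^I\Psi\in\mathcal H$ for all $k,I$. This justifies the integrations by parts below. Set
\[
P_0=r^{\frac52}\Box_m r^{-\frac12}=\partial_s^2+\Delta_{\mathbb S^2}-\tfrac14-(r\partial_t)^2,\qquad P=r^{\frac52}\Box_gr^{-\frac12}.
\]

\begin{lem}[Carleman estimates]\label{carl}
\leavevmode
\begin{enumerate}[I)]
\item If $\beta>0$ and $\beta-\frac12\notin\mathbb Z$, then
\begin{equation}\label{flatcarl}
\|r^\beta\Psi\|\leqslant C_\beta\|r^\beta P_0\Psi\| .
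\end{equation}
\item Let $\varphi=s+e^{-\delta s/2}$. There are $s_1$ and $\beta_1$, depending only on the constants in the assumptions, such that for $\beta\geqslant\beta_1$ and $\Psi$ supported in $s\geqslant s_1$,
\begin{equation}\label{curvedcarl}
\beta^{\frac12}\|e^{\beta\varphi}r^{-\frac\delta4}(\beta\Psi,\cZ\Psi)\|\lesssim\|e^{\beta\varphi}P\Psi\| .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
For any weight $\varphi(s)$ we have $e^{\beta\varphi}P_0e^{-\beta\varphi}=\mathsf S_0+\mathsf A_0$, with symmetric and skew-symmetric parts
\[
\mathsf S_0=P_0+\beta^2\varphi'^2,\qquad \mathsf A_0=-\beta(2\varphi'\partial_s+\varphi'').
\]
Let $v=e^{\beta\varphi}\Psi$. Then $\|(\mathsf S_0+\mathsf A_0)v\|^2=\|\mathsf S_0v\|^2+\|\mathsf A_0v\|^2+\langle[\mathsf S_0,\mathsf A_0]v,v\rangle$, and a direct computation gives
\begin{equation}\label{comm}
\langle[\mathsf S_0,\mathsf A_0]v,v\rangle=\int4\beta\varphi''|\partial_sv|^2+4\beta\varphi'|r\partial_tv|^2+\big(4\beta^3\varphi'^2\varphi''-\beta\varphi''''\big)|v|^2 .
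\end{equation}

\Part{1}{The flat estimate} Take $\varphi=s$. The identities above show that $\|r^\beta P_0\Psi\|$ controls $\|\mathsf S_0v\|$, $\|\partial_sv\|$ and $\|r\partial_tv\|$. If $v$ is a spherical harmonic of degree $l$ in the angular variables, then
\[
\langle\mathsf S_0v,v\rangle=\big(\beta^2-(l+\tfrac12)^2\big)\|v\|^2-\|\partial_sv\|^2+\|r\partial_tv\|^2 .
\]
The first coefficient is bounded away from zero uniformly in $l$. So $\|v\|$ is controlled as well, and summing over $l$ gives \eqref{flatcarl}.

\Part{2}{The curved estimate} Now $\varphi'\geqslant\frac12$, $\varphi''=\frac14\delta^2r^{-\delta/2}$, and the higher derivatives of $\varphi$ are $O(\varphi'')$. By Lemma \ref{symbol},
\[
P=P_0+\sum\cZ_ja^{jk}\cZ_k+\sum a^j\cZ_j+a,
\]
where the coefficients are real fields in $S^{-\delta}$ and $a^{jk}=a^{kj}$. Let $\mathsf S$ and $\mathsf A$ be the symmetric and skew-symmetric parts of the conjugate of $P_0+\sum\cZ_ja^{jk}\cZ_k$. Set
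\[
\mathcal E=\beta\|r^{-\frac\delta2}(\beta v,\cZ v)\|^2 .
\]
The lower order terms of $P$ give $\|(\mathsf S+\mathsf A)v\|^2\lesssim\|e^{\beta\varphi}P\Psi\|^2+\mathcal E$.

The operator $\mathsf S-\mathsf S_0$ is at most quadratic in $(\cZ,\beta)$, and $\mathsf A-\mathsf A_0$ is $\beta$ times a first order operator. Both have coefficients in $S^{-\delta}$. So $[\mathsf S,\mathsf A]-[\mathsf S_0,\mathsf A_0]$ is $\beta$ times an operator which is at most quadratic in $(\cZ,\beta)$, with coefficients in $S^{-\delta}$. After one integration by parts its quadratic form is $O(\mathcal E)$. For large $\beta$, \eqref{comm} now yields
\[
\|\mathsf Sv\|^2+\beta\|r^{-\frac\delta4}(\beta v,\partial_sv)\|^2+\beta\|r\partial_tv\|^2\lesssim\|e^{\beta\varphi}P\Psi\|^2+\mathcal E .
\]
To recover the angular derivatives, pair $\mathsf Sv$ with $\beta\varphi''v$ and integrate by parts. This bounds $\beta\int\varphi''|\nabla_{\mathbb S^2}v|^2$ by the left side above plus $\mathcal E$, up to a constant. Altogether,
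\[
\beta\|r^{-\frac\delta4}(\beta v,\cZ v)\|^2\lesssim\|e^{\beta\varphi}P\Psi\|^2+\mathcal E .
\]
The error $\mathcal E$ is at most $e^{-\delta s_1/2}$ times the left side, so it is absorbed for large $s_1$. This proves \eqref{curvedcarl}.
\end{proof}

\end{document}
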